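\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\chit}{\chi_{\mathrm{top}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Pencils of general curves on a rational surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general curve of genus $g\geq 2$ moves in a pencil on a rational surface if and only if $g\leq 10$. Nothing is assumed about the base points or the singular members of the pencil.
\end{abstract}

\maketitle

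\section{Introduction}

All varieties are defined over the complex numbers. In 1915 Severi \cite{severi} used linear systems of plane curves with assigned singular points to show that the moduli space $\M_g$ is unirational for $g\leq 10$. It is a classical problem, going back to Severi and B.~Segre \cite{segre}, to decide whether a general curve of higher genus can move in a linear system of plane curves at all, once arbitrary singularities in arbitrary position are allowed. We show that it cannot.

\begin{thm}\label{main}
Let $C$ be a very general curve of genus $g\geq 2$. There is a smooth projective rational surface containing $C$ with $\dim|C|\geq 1$ if and only if $g\leq 10$.
\end{thm}

The existence for $g\le 10$ is classical, and the content of the theorem is the non-existence for $g\geq 11$. It has the following consequences for plane models and for rational curves in $\M_g$.

\begin{cor}\label{cor}
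Let $C$ be a very general curve of genus $g\geq 11$.
\begin{enumerate}
\item If $C$ lies on a smooth projective rational surface, then its normal bundle has no nonzero section.
\item If $C$ has a plane model of degree $d$ whose singular points, including the infinitely near ones, have multiplicities $m_i$, then $\sum m_i^2\geq d^2-g+1$.
\item If $C$ is a fiber of a non-isotrivial fibration of a smooth projective surface $X$ over $\PP^1$, then $X$ has nonnegative Kodaira dimension.
\end{enumerate}
\end{cor}

Here is how this compares with earlier work. A pencil as in Theorem~\ref{main} gives a rational curve through a general point of $\M_g$. For $g\geq 22$ the theorem therefore follows from the results on the Kodaira dimension of $\M_g$ due to Harris--Mumford \cite{hm}, Eisenbud--Harris \cite{eh} and Farkas--Jensen--Payne \cite{fjp}. No such argument is possible for $11\leq g\leq 15$, where $\M_g$ is uniruled (see \cite{verra}). Segre \cite{segre}, Castorena--Ciliberto \cite{cc} and Verra \cite{verra} obtain restrictions under further hypotheses on the linear system, concerning its dimension or its base points. Sernesi \cite{sernesi} bounds the genus for several classes of surfaces of nonnegative Kodaira dimension. To our knowledge the problem for arbitrary pencils on rational surfaces was open for $11\leq g\leq 21$. Our proof covers all $g\geq 11$ and does not use the Kodaira dimension of $\M_g$.

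The idea of converting general moduli into a Riemann--Roch inequality on the total space of the pencil is that of \cite{sernesi}. If $X\to\PP^1$ is a fibration of a rational surface with general moduli and irreducible nodal singular fibers, the inequality reads
\[
2K_X\cdot(K_X+C)+g-10\leq 0.
\]
It says that the canonical class $13\lambda-2\delta$ of the moduli stack \cite{hm} has degree at most $-2$ on a free rational curve. For an arbitrary pencil, the right side has to be replaced by the sum $P$ of the arithmetic genera of the divisors $F-F_{\red}$, where $F$ runs over the non-reduced fibers. Controlling $P$ is the main difficulty.

\begin{ex}
A general curve of genus $11$ has a plane model of degree $10$ with $25$ nodes. After blowing up the nodes we have $C^2=0$, so the self-intersection does not prevent $C$ from moving. If the nodes were to lie on a smooth quintic $Q$, then $C$ and $2Q$ would span a pencil. The left side of the inequality is $9$, and the fiber $2Q$ would contribute $6$ to $P$. This numerical type is the last one to be excluded in Proposition~\ref{last}.
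\end{ex}

The paper is organized as follows. In \S 2 we collect the facts we need about singular fibers and adjoint systems. The non-existence statement is proved in \S 3. There we bound $P$ from below by a vanishing statement for logarithmic forms, and from above by restricting an adjoint system to $C$. The existence statement and Corollary~\ref{cor} are proved in \S 4.

\section{Setup and notation}

We call a smooth curve of genus $g$ \emph{generic} if its point in $\M_g$ lies on no proper subvariety defined over $\Qbar$. A very general curve is generic. If a linear system has a smooth generic member, then its very general member is generic. A generic curve of genus $g\geq 3$ has no nontrivial automorphism and no map of degree greater than one onto an irrational curve.

Besides the cone theorem and Kawamata--Viehweg vanishing for surfaces, we use two standard theorems.

\begin{thm}[\cite{gh}]\label{bn}
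If a generic curve of genus $g$ has a linear series of dimension $r$ and degree $d$, then $d\geq r+\frac{r}{r+1}g$.
\end{thm}

\begin{thm}[\cite{arakelov}]\label{arak}
For a finite set $B\subset\PP^1$ and $g\geq 2$, there are only finitely many non-isotrivial families of smooth projective curves of genus $g$ over $\PP^1\setminus B$.
\end{thm}

\begin{lemma}\label{ks}
Let $C$ be a generic curve of genus $g\geq 3$ on a smooth projective surface $S$, and let $\Delta\subset S$ be a possibly empty normal crossing divisor disjoint from $C$. Then the restriction map
\[
H^0(S,\Omega^1_S(\log\Delta)(K_S+C))\to H^0(C,2K_C)
\]
is zero.
\end{lemma}

\begin{proof}
Spread out $(S,\Delta,C)$ over a smooth $\Qbar$-variety $T$, so that the given triple lies over a complex point $t$ contained in no proper $\Qbar$-subvariety. Since $C$ is generic, $T\to\M_g$ is dominant, and hence smooth at $t$. The Kodaira--Spencer map to $H^1(C,T_C)$ is therefore surjective, and it factors through $H^1(S,T_S(-\log(\Delta+C)))$. So the connecting map on $H^1(C,T_C)$ for
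\[
0\to T_S(-\log\Delta)(-C)\to T_S(-\log(\Delta+C))\to T_C\to 0
\]
is zero. Its Serre dual is the map in the statement.
\end{proof}

For the rest of this section, $X$ is a smooth projective rational surface and $f:X\to\PP^1$ is a fibration with general fiber $C$ of genus $g\geq 2$. We assume that $f$ is relatively minimal, so $K_X$ has nonnegative degree on every component of a fiber. We write $K$ for the canonical class of the surface under discussion, and set
\[
a=K_X\cdot(K_X+C)=K_X^2+2g-2 .
\]

Let $F$ be a singular fiber. Put $D_F=F-F_{\red}$, and let $\mu_F$ be the sum of the Milnor numbers of $F_{\red}$. Blow up the non-nodal singular points of the reduced total transform of $F$ until none remain, and let $\nu$ run over the multiplicities of the reduced total transform at these centers. Define
\[
\mu'_F=\mu_F-\sum\tfrac12(\nu-2)(\nu-3),\qquad
z_F=\begin{cases}\mu'_F-1&\text{if $F$ is reduced,}\\ \mu'_F&\text{otherwise.}\end{cases}
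\]
We call $F$ a \emph{pure multiple} if $F=kF_{\red}$ with $k\geq 2$. Let $s$ be the number of singular fibers and $u$ the number of pure multiples, and put
\[
D=\sum D_F,\qquad z=\sum z_F,\qquad P=\sum_{D_F\neq 0}p_a(D_F).
\]

\begin{lemma}\label{fibers}
Let $F$ be a singular fiber with $c$ components, and let $e_F=\chit(F)-(2-2g)$.
\begin{enumerate}
\item $e_F=K\cdot D_F-D_F^2+\mu_F$, and $\sum e_F=6g+6-a$.
\item A node of $F_{\red}$ contributes $1$ to $\mu'_F$, and any other singular point with $r$ branches contributes at least $r+1$. Hence $\mu_F\geq\mu'_F\geq c-1$, and $\mu'_F=c-1$ only if $F_{\red}$ is a nodal curve whose dual graph is a tree.
\item If $F$ is non-reduced and not a pure multiple, then $D_F^2\leq-1$ and $z_F\geq 2$.
\item If a birational morphism from $X$ to a smooth surface contracts $v\geq0$ components of $F$, then $z_F\geq v$.
\end{enumerate}
\end{lemma}

\begin{proof}
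A reduced curve $\Gamma$ with total Milnor number $\mu$ satisfies $\chit(\Gamma)=\mu-(K+\Gamma)\cdot\Gamma$. Taking $\Gamma=F-D_F$ gives the first formula in (1). The second follows from $\chit(X)=12-K^2=2(2-2g)+\sum e_F$.

Blowing up a point of multiplicity $\nu$ and taking the reduced total transform raises $\chit(\Gamma)$ by $1$ and lowers $(K+\Gamma)\cdot\Gamma$ by $(\nu-1)(\nu-2)$. It thus lowers $\mu$ by $(\nu-1)(\nu-2)-1$. If $\beta$ blowups are made over a singular point with $r$ branches, they leave $\beta+r-1$ nodes. So the Milnor number of this point is $r-1+\sum(\nu-1)(\nu-2)$, and its contribution to $\mu'_F$ is
\[
r-1+\sum\tfrac12(\nu-2)(\nu+1).
\]
The Milnor number equals $r-1$ only for a node, so otherwise some $\nu\geq 3$. Since $F$ is connected, the sum of the numbers $r-1$ is at least $c-1$. This proves (2).

In (3), $D_F^2<0$ by Zariski's lemma. If $\mu'_F\leq 1$, then $F_{\red}$ is irreducible or consists of two curves meeting once transversally. In the second case each multiplicity divides the other. So $F$ would be a pure multiple.

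For (4), we have $v\leq c-1$, so by (2) we may assume that $F$ is a reduced nodal tree and $z_F=c-2$. This tree has at least two leaves. They have self-intersection $-1$, so they are irrational by minimality and are not contracted.
\end{proof}

Next we run the classical adjunction process. We keep the letter $C$ for its images under contractions, which are nef, and call $C\cdot E$ the \emph{degree} of a curve $E$. Starting from $X$, contract a $(-1)$-curve of least degree, and repeat until a Hirzebruch surface is reached. If that surface is $\FF_1$ and its $(-1)$-curve has at most half the degree of a fiber of the ruling, contract this curve too. Let $m_1,m_2,\ldots$ be the degrees of the contracted curves. Minimality of $f$ gives $m_1\geq 1$.

Let $\Lambda$ be a general line if the last surface is $\PP^2$, and otherwise a general fiber of its ruling of least degree. We also write $\Lambda$ for its preimages. Put
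\[
\tau=\frac{C\cdot\Lambda}{-K\cdot\Lambda}.
\]
By the cone theorem, $C+m_iK$ is nef on the source of the $i$th contraction, and $C+\tau K$ is nef on the last surface. Nef classes push forward to nef classes, so $m_1\leq m_2\leq\cdots\leq\tau$.

Let $Y_j$ be the surface reached after all contractions with $m_i\leq j$, and put $Y=Y_1$. Let $n$ and $\delta$ be the numbers of contractions with $m_i=1$ and $m_i=2$ respectively. On $Y$ the curve $C$ is smooth with $C^2=n$. It moves in a pencil whose base points are resolved by $X\to Y$.

\begin{lemma}\label{adj}
If $\tau>3$, then
\begin{align}
2\tau a+(\tau-1)n&\geq(\tau-2)(2g-2),\label{adj1}\\
6a+3n+\delta&\geq 5g-6.\label{adj2}
\end{align}
\end{lemma}

\begin{proof}
On $Y_j$ we have
\[
(C+tK)\cdot(C+t'K)=tt'a-(tt'-t-t')(2g-2)+\sum_{m_i\leq j}(t-m_i)(t'-m_i).
\]
On $Y$ the class $C+2K$ is nef, and $C+\tau K$ is the sum of a nef class and an effective one. Their product is nonnegative, which is \eqref{adj1}.

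On $Y_3$ both $C$ and $C+tK$ are nef for some $t>3$. Since $C\cdot(C+K)>0$, the numbers $C^2$ and $C\cdot(C+tK)$ are not both zero. Hence $C+3K$ is nef and big. Kawamata--Viehweg vanishing gives
\[
0\leq\chi(Y_3,C+4K)=1+\tfrac12(C+3K)\cdot(C+4K)=6a+3n+\delta+6-5g.\qedhere
\]
\end{proof}

Call a curve \emph{horizontal} if its strict transform on $X$ is not contained in a fiber. Let $n_0$ and $\delta_0$ be the numbers of horizontal curves among the contracted curves with $m_i=1$ and $m_i=2$. Put $v_1=n-n_0$ and $v_2=\delta-\delta_0$. By Lemma~\ref{fibers}(4),
\begin{equation}\label{vz}
v_1+v_2\leq z.
\end{equation}

When we blow up a point of an exceptional curve, the degree of that curve drops by the multiplicity of $C$ at the point. It follows that the $n_0$ horizontal curves with $m_i=1$ are disjoint $(-1)$-sections of $f$, one over each distinct base point of the pencil on $Y$. The other $v_1$ are $(-2)$-curves in fibers. In the same way, the $\delta_0$ horizontal curves with $m_i=2$ are $(-1)$-curves of degree $2$ on $Y$.

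Let $D_Y$ be the pushforward of $D$ to $Y$.

\begin{lemma}\label{form}
On $Y$ we have $D_Y\cdot C\leq v_1$, and $D_Y\cdot R\leq 2C\cdot R-2$ for every smooth horizontal rational curve $R$.
\end{lemma}

\begin{proof}
Let the sections $x,y$ generate the pencil, with $C=\{x=0\}$. The twisted form $x\,dy-y\,dx$ is divisible by the equation of $D_Y$. The quotient is a section $\eta$ of $\Omega^1_Y(2C-D_Y)$. Its pullback to $R$ is nonzero, which gives the second inequality.

All members of the pencil are integral curves of $\eta$, so $\eta$ vanishes at each base point. Along $C$ the form $\eta$ is conormal. It thus gives a nonzero section of $\mO_C(C-D_Y)$ with at least $n_0$ zeros, and $n-D_Y\cdot C\geq n_0$.
\end{proof}

\section{A generic curve of genus at least $11$ does not move}

Suppose that a generic curve of genus $g\geq 11$ moves on a rational surface. Choose a pencil containing it, resolve the base points, and contract the $(-1)$-curves in the fibers. We arrive at the following situation, which we will show to be impossible.

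\begin{hyp}\label{H}
The map $f:X\to\PP^1$ is a relatively minimal fibration of a smooth projective rational surface, and its very general fiber $C$ is a generic curve of genus $g\geq 11$.
\end{hyp}

The fibration is not isotrivial. Otherwise, as $C$ has no automorphisms, $X$ would be birational to $C\times\PP^1$. The curves $\Lambda$ cut out on $C$ either a net of degree $3\tau$ or a pencil of degree $2\tau$. By Theorem~\ref{bn},
\begin{equation}\label{tau}
\tau\geq\tfrac{10}{3},\qquad\text{and}\qquad\tau\geq\tfrac{11}{3}\ \text{ if } g\geq 13.
\end{equation}
In particular Lemma~\ref{adj} applies.

\subsection{Inequalities from moduli}

\begin{prop}\label{logineq}
Under Hypothesis~\ref{H}, we have $P\geq 2a+g-10+z$.
\end{prop}

\begin{proof}
Let $\bar X\to X$ be the sequence of blowups used to define the numbers $\mu'_F$, and let $\Delta\subset\bar X$ be the reduced preimage of the $s$ singular fibers. Near a point of $\Delta$ the fibration is given by a monomial in local coordinates. So there is an exact sequence of vector bundles
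\[
0\to\mO_{\bar X}((s-2)C)\to\Omega^1_{\bar X}(\log\Delta)\to\mO_{\bar X}(W)\to 0,
\]
where $W=K+\Delta+(2-s)C$ restricts to $K_C$ on a smooth fiber. Twist by $K+C$. By Lemma~\ref{ks}, the image in $H^0(K+W+C)$ of any section of the middle term vanishes on a very general fiber, and hence is zero. Therefore
\[
h^0(K+W+C)\leq h^1(K+(s-1)C)=h^1(-(s-1)C)=s-2 .
\]
The last equality comes from the ideal sequence of $s-1$ distinct smooth fibers and $H^1(\mO_{\bar X})=0$. Also $h^2(K+W+C)=h^0(-W-C)=0$. Thus $\chi(K+W+C)\leq s-2$.

At a center of multiplicity $\nu$ with exceptional curve $E$, the class $K+\Delta$ changes by $-(\nu-2)E$ and $2K+\Delta$ changes by $-(\nu-3)E$. This lowers the Euler characteristic by $\frac12(\nu-2)(\nu-3)$. On $X$ itself, the class corresponding to $W$ is $K+2C-D$. Riemann--Roch on $X$ now gives
\[
1+K^2+9(g-1)-\tfrac12(3K\cdot D-D^2)-\sum(\mu_F-\mu'_F)\leq s-2.
\]
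By Lemma~\ref{fibers}(1),
\[
s=6g+6-a-K\cdot D+D^2-\sum(\mu_F-1).
\]
Substituting this and $K^2=a-2g+2$, we obtain
\[
2a+g-10+\sum(\mu'_F-1)\leq\tfrac12(K\cdot D+D^2)=\sum_{D_F\neq0}(p_a(D_F)-1),
\]
which is the assertion.
\end{proof}

\begin{prop}\label{euler}
Under Hypothesis~\ref{H}, we have $u\leq 1$ and
\begin{equation}\label{abound}
10a+5z\leq 2g+54+6u.
\end{equation}
\end{prop}

\begin{proof}
Spread out $f$ together with its fiber $C$ as in Lemma~\ref{ks}. We get a family of non-isotrivial fibrations with $s$ singular fibers, whose smooth fibers dominate $\M_g$. By Theorem~\ref{arak}, the fibrations with a given set of critical values account for at most a curve in $\M_g$. Up to automorphisms of $\PP^1$, these sets depend on $\max(s-3,0)$ parameters. Hence $s\geq 3g-1$, and
\[
\sum(e_F-1)\leq 3g+7-a.
\]
For a reduced fiber, $e_F-1\geq z_F$. For a non-reduced fiber,
\[
e_F-1=2p_a(D_F)-2D_F^2+\mu_F-3 .
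\]
This is at least $2p_a(D_F)+z_F-3$ if $F$ is a pure multiple. Otherwise it is at least $2p_a(D_F)+z_F/2$, by Lemma~\ref{fibers}(3). Summing gives $2P+z/2\leq 3g+7-a+3u$, and \eqref{abound} follows from Proposition~\ref{logineq}.

Since $X$ is simply connected, the orbifold fundamental group of the base is trivial. So $f$ has at most two multiple fibers, and their multiplicities are coprime. Suppose $u=2$, with multiplicities $k,k'$. Then $C$ is divisible by $kk'\geq 6$ in $\operatorname{Pic}X$, so $n=\delta=0$. Moreover $kk'$ divides $g-1$, by adjunction on the two reduced fibers. Now \eqref{adj2} and \eqref{abound} give $6a\geq 5g-6$ and $5a\leq g+33$. For $g\geq 11$ the only integer solution is $g=12$, $a=9$. But then $g-1$ is prime, a contradiction.
\end{proof}

\subsection{The pencil on $Y$ is complete}

Put $\epsilon=10-2a-n$. With this notation \eqref{adj1} becomes
\begin{equation}\label{eps}
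n+\tau\epsilon\leq 10\tau-(\tau-2)(2g-2).
\end{equation}

\begin{prop}\label{complete}
Under Hypothesis~\ref{H}, the system $|C|$ on $Y$ has dimension $1$. Consequently, if $h=h^0(X,K+D-C)$, then
\begin{equation}\label{hbound}
2a+n_0+z\leq 10+h.
\end{equation}
\end{prop}

\begin{proof}
Suppose $\dim|C|\geq 2$ on $Y$. The general member is irreducible, so $|C|$ defines a generically finite map. The members through a general point therefore have varying tangent directions. By Lemma~\ref{ks}, a section of $\Omega^1_Y(K+C)$ pulls back to zero on a very general member. It follows that
\[
h^2(T_Y(-C))=h^0(\Omega^1_Y(K+C))=0 .
\]
We also have $h^0(T_Y(-C))=0$, because the summands of $T_Y|_\Lambda$ have degree at most $2$ while $C\cdot\Lambda\geq 7$. Hence
\[
0\geq\chi(T_Y(-C))=2K_Y^2-10+4g-4-n=-\epsilon .
\]
Then \eqref{eps} and \eqref{tau} give $n\leq 40-10\tau<7$. But $\mO_C(C)$ has degree $n$ and at least two sections. This contradicts Theorem~\ref{bn}.

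Thus $h^0(\mO_C(C))=1$ on $Y$. The sum $N_0$ of the $n_0$ distinct base points is contained in a divisor of this line bundle, so $h^0(K_C-N_0)=g-n_0$.

Return to $X$. A section of $f$ meets only fiber components of multiplicity one. So $K+D$ has intersection number $-1$ with each $(-1)$-section, and all sections of $K+D$ vanish on $N_0$. Since $H^1(\mO_X)=H^2(\mO_X)=0$, restricting to $C$ gives
\[
P\leq h^1(\mO_D)=h^0(K+D)\leq g-n_0+h.
\]
Combining this with Proposition~\ref{logineq} proves \eqref{hbound}.
\end{proof}

\subsection{Vanishing of $H^0(X,K+D-C)$}

\begin{prop}\label{hzero}
Under Hypothesis~\ref{H}, we have $h=0$.
\end{prop}

\begin{proof}
Suppose $h>0$. Since $K$ is not effective, $f$ has at least two non-reduced fibers. By Lemma~\ref{fibers}(3), $z\geq 4$ if $u=0$, and $z\geq 2$ if $u=1$.

We first produce a linear series on $C$. On $Y$, the class $G=K+D_Y-C$ has at least $h$ independent sections. By Lemma~\ref{form},
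\[
(G-C)\cdot\Lambda\leq K\cdot\Lambda-2<0,
\]
so these sections restrict injectively to $C$. The same lemma gives $G\cdot C\leq 2g-2-2n+v_1$. It also gives $G\cdot R\leq -1$ for each of the $\delta_0$ horizontal $(-1)$-curves $R$ of degree $2$, so these are fixed components of $|G|$. Removing them, and adding base points if necessary, we see that $C$ has a linear series of dimension $h-1$ and degree
\[
d=2g-2-2n_0-2\delta_0-v_1.
\]

Write \eqref{adj2} in the form
\begin{equation}\label{adj3}
5g-6\leq 6a+3n_0+\delta_0+3v_1+v_2,
\end{equation}
and write \eqref{abound} as $6a+3z\leq(6g+162+18u)/5$.

We claim that $d\leq 13$. If $u=0$, then \eqref{adj3}, \eqref{vz} and $z\geq 4$ give
\[
5g-6\leq 6a+\tfrac32z+\tfrac32(2g-2-d)\leq\tfrac15(6g+132)+\tfrac32(2g-2-d).
\]
So $15d\leq 294-8g\leq 206$. If $u=1$, then $f$ has no section, so $n=0$. Using $z\geq 2$ we get
\[
5g-6\leq 6a+z+\tfrac12(2g-2-d)\leq\tfrac15(6g+160)+\tfrac12(2g-2-d).
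\]
So $5d\leq 370-28g\leq 62$. The claim holds in both cases.

On the other hand, insert \eqref{hbound} and $2\delta_0\leq 2g-2-d-v_1$ into \eqref{adj3}. By \eqref{vz} the result is
\[
3h\geq 4g-35+\tfrac12d+3z-\tfrac52v_1-v_2\geq 4g-35+\tfrac12d+\tfrac12z\geq 10+\tfrac12d .
\]
Thus $h\geq 4$, and Theorem~\ref{bn} gives $d\geq 12$. Then $h\geq 6$, and Theorem~\ref{bn} gives $d\geq 15$. This contradicts the claim.
\end{proof}

\subsection{The remaining numerical types}

With $h=0$, the inequalities \eqref{hbound} and \eqref{vz} and Proposition~\ref{logineq} read
\begin{equation}\label{final}
0\leq z-v_1\leq\epsilon,\qquad P\geq g-n_0-\epsilon+(z-v_1).
\end{equation}
By \eqref{tau}, the right side of \eqref{eps} is negative for $g\geq 13$. It is at most $4$ for $g=12$, and equals $40-10\tau\leq\frac{20}3$ for $g=11$. Since $n\equiv\epsilon \pmod 2$, only three cases remain:
\begin{enumerate}
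\item[(A)] $g\in\{11,12\}$, $\epsilon=0$ and $n\leq 6$;
\item[(B)] $g=11$, $\epsilon=1$ and $n\in\{1,3\}$;
\item[(C)] $g=11$, $\epsilon=2$, $n=0$ and $\tau=\frac{10}{3}$.
\end{enumerate}

\begin{prop}\label{last}
Under Hypothesis~\ref{H}, none of the cases {\rm (A)}, {\rm (B)}, {\rm (C)} occurs.
\end{prop}

\begin{proof}
We begin with three observations. First, \eqref{adj2} gives $\delta\geq 5g-36>0$, so $Y$ contains a curve of degree $2$. A non-reduced member of the pencil on $Y$ with irreducible support therefore has the form $2\Theta$. There is at most one such member. Indeed, for two of them the curves $\Theta$ would be linearly equivalent, and the general member would be reducible.

Second, we have $p_a(D_F)\leq h^1(\mO_{D_F})=h^0(K+D_F)$ for each non-reduced fiber $F$. If the corresponding member on $Y$ is reduced, this number is at most $h^0(K_Y)=0$. In all three cases $P>0$ by \eqref{final}, so some member on $Y$ is non-reduced.

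Third, suppose that a non-reduced member on $Y$ has $t$ components, and that $X\to Y$ contracts $v$ components of the corresponding fiber $F$. Then $z_F-v\geq t-1$ by Lemma~\ref{fibers}(2), with equality only if $F_{\red}$ is a nodal tree. By Lemma~\ref{fibers}(4), the sum of the numbers $t-1$ over all non-reduced members is at most $z-v_1\leq\epsilon$.

\emph{Case} (A). There is exactly one non-reduced member, and it has the form $2\Theta$. The base divisor on $C$ is $2\Theta|_C$, so $n_0\leq 3$. By \eqref{final}, $P\geq g-3$. This contradicts
\[
P\leq h^0(Y,K+\Theta)=p_a(\Theta)=\frac{g+1}{2}-\frac n8 .
\]

\emph{Case} (B). Since $n$ is odd, no member has the form $2\Theta$. So there is exactly one non-reduced member $k_1\Theta_1+k_2\Theta_2$. Moreover $z-v_1=1$, and the corresponding fiber $F$ is supported on a nodal tree. By \eqref{final}, $p_a(D_F)\geq P\geq 8$, and therefore $K\cdot D_F\geq 14$.

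We have $K\cdot F=20$, and the components of $F$ other than the strict transforms of $\Theta_1,\Theta_2$ are $(-2)$-curves. If $k_1,k_2\leq 3$, we would get $K\cdot D_F\leq\frac23\cdot20<14$. So we may assume $k_1\geq 4$. As $C^2=n\leq 3$ on $Y$, the curve $\Theta_1$ is disjoint from $C$ and contains no base point. It is therefore a leaf of the tree, attached to $\Theta_2$. Now $F\cdot\Theta_1=0$ shows that $k_1$ divides $k_2$. Then $k_2\geq 4$, so $\Theta_2$ is also disjoint from $C$. This contradicts $n>0$.

\emph{Case} (C). Here $X=Y$, and \eqref{final} gives $z\leq 2$ and $P\geq 9$. Since $2\tau$ is not an integer, the last surface is $\PP^2$, on which $C$ has degree $10$. All $m_i$ equal $2$ or $3$. The equations $\sum m_i^2=100$ and $\sum m_i(m_i-1)=50$ force $25$ double points and no triple point.

Let $E_i$ be the total transforms on $X$ of the exceptional curves. Then
\[
C=10\Lambda-2\sum E_i=2(2\Lambda-K).
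\]
Every fiber component $\Theta$ thus satisfies $K\cdot\Theta=2\Lambda\cdot\Theta$, and so $\Theta^2$ is even.

Suppose that a non-reduced fiber $F=\sum k_i\Theta_i$ is not a pure multiple. Then $\mu'_F=2$ and $F$ is reducible, so the singular points of $F_{\red}$ are exactly two nodes. There are three possibilities.
\begin{itemize}
\item Two components meet once. Then each $k_i$ divides the other.
\item Two components meet twice. Then $\Theta_1^2\Theta_2^2=4$, so both self-intersections are $-2$.
\item Three components form a chain, with $\Theta_2$ in the middle. Then $k_1$ and $k_3$ divide $k_2$, and $k_1+k_3=-k_2\Theta_2^2\geq 2k_2$.
\end{itemize}
In each case all $k_i$ are equal, a contradiction. So every non-reduced fiber is a pure multiple. There is at most one, by Proposition~\ref{euler}, and its multiplicity divides $C\cdot E_1=2$. Hence $P\leq (g+1)/2=6$, which contradicts $P\geq 9$.
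\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $g\geq 11$]
If a generic curve of genus $g\geq 11$ moves on a rational surface, then Hypothesis~\ref{H} holds for some fibration. Propositions~\ref{complete} and~\ref{hzero} place this fibration in one of the cases (A), (B), (C). Proposition~\ref{last} excludes all three.
\end{proof}

\section{Plane models and low genus}

If $C$ is a smooth curve of genus $g$ on a rational surface, Riemann--Roch gives
\begin{equation}\label{rr}
\dim|C|\geq C^2-g+1 .
\end{equation}
For completeness we recall the classical models which show that our bound is sharp.

\begin{proof}[Proof of Theorem~\ref{main} for $g\leq 10$]
Let $\Gamma$ be a birational model of $C$ on a smooth rational surface, and resolve its singularities by blowing up. Since $m^2\leq 2m(m-1)$ for $m\geq 2$, the strict transform satisfies
\[
C^2\geq\Gamma^2-4(p_a(\Gamma)-g).
\]
For $g\leq 9$, take a plane model of degree $d=g+2-\lfloor g/3\rfloor$, which a general curve possesses \cite[Chapter V]{acgh}. We obtain the following bounds.
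\[
\begin{array}{c|cccccccc}
g&2&3&4&5&6&7&8&9\\ \hline
d&4&4&5&6&6&7&8&8\\
C^2\geq&12&16&17&16&20&17&12&16
\end{array}
\]
A general curve of genus $10$ has gonality $6$ and more than one pencil of degree $6$. Two distinct pencils map it birationally to a curve of bidegree $(6,6)$ on $\PP^1\times\PP^1$, and then $C^2\geq 72-60=12$. In every case $\dim|C|\geq 1$ by \eqref{rr}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
On a rational surface $h^0(\mO_C(C))=\dim|C|$, so (1) follows from Theorem~\ref{main}. For (2), resolve the singularities of the plane model and apply \eqref{rr}.

For (3), suppose $X$ has negative Kodaira dimension. It is not rational by Theorem~\ref{main}, so it is ruled over an irrational curve $B$. A very general fiber of $X\to\PP^1$ is generic and dominates $B$, so it is isomorphic to $B$. The fibration is then isotrivial, contrary to assumption.
\end{proof}

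\begin{thebibliography}{99}

\bibitem{arakelov} S.~Ju.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971).

\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of Algebraic Curves, Volume I}, Springer, 1985.

\bibitem{cc} A.~Castorena and C.~Ciliberto, \emph{On a theorem of Castelnuovo and applications to moduli}, Kyoto J. Math. \textbf{51} (2011).

\bibitem{eh} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq 23$}, Invent. Math. \textbf{90} (1987).

\bibitem{fjp} G.~Farkas, D.~Jensen and S.~Payne, \emph{The Kodaira dimensions of $\overline{\M}_{22}$ and $\overline{\M}_{23}$}, arXiv:2005.00622.

\bibitem{gh} P.~Griffiths and J.~Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. \textbf{47} (1980).

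\bibitem{hm} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem{segre} B.~Segre, \emph{Sui moduli delle curve algebriche}, Ann. Mat. Pura Appl. \textbf{7} (1929).

\bibitem{sernesi} E.~Sernesi, \emph{General curves on algebraic surfaces}, J. Reine Angew. Math. \textbf{702} (2015).

\bibitem{severi} F.~Severi, \emph{Sulla classificazione delle curve algebriche e sul teorema d'esistenza di Riemann}, Rend. R. Accad. Lincei \textbf{24} (1915).

\bibitem{verra} A.~Verra, \emph{Rational parametrizations of moduli spaces of curves}, in Handbook of Moduli, Vol.~III, International Press, 2013.

\end{thebibliography}

\end{document}
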